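\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defrem}[theorem]{Definition and Remark}
\newtheorem{ad-hoc}[theorem]{ }
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\eps}{\varepsilon}

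\title[Large deviations of outliers and c-freeness]{Large deviations of
outliers for polynomials in random matrices, and their relation to
c-freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Infinitesimal freeness and c-freeness describe the typical outlying
eigenvalues of large random matrices and their eigenvectors. We study the
corresponding large deviations. For every selfadjoint matrix polynomial in
independent GUE matrices, Haar unitaries and a strongly convergent
deterministic family, we prove that the largest eigenvalue satisfies a large
deviation principle at speed $N$. The rate function is given by a
finite-dimensional variational formula: it is the difference between the
lower limit at infinity and the infimum of an explicit function on a cone of
positive matrices. The same formula gives the cost of an outlier in any
spectral gap, also in the presence of spikes, and the cost of a point of
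pseudospectrum for a polynomial which is not selfadjoint. Conditionally on
such an event, the matrices are asymptotically c-free with respect to a
subspace of bounded dimension which carries the eigenvector.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the probability that a polynomial in large independent
random matrices has an eigenvalue where free probability predicts none, and
about the form taken by the matrices when this happens.

\subsection{Description of framework.}

Two refinements of free independence keep track of effects of bounded rank.
In {\em c-freeness} \cite{BLS} the trace is accompanied by a second state,
and in {\em infinitesimal freeness} \cite{BS} by a first order correction.
F\'evrier, Mastnak, Nica and Szpojankowski \cite{FMNS} constructed a map
which turns c-free products into infinitesimally free products, in any
number of variables. Both notions have a meaning for random matrices. The
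correction to the trace detects outlying eigenvalues \cite{Sh}, and the
second state detects individual vectors, such as the eigenvectors of these
outliers \cite{CDG, CG}.

These results are laws of large numbers. An outlier at an atypical place has
a probability which is exponentially small in the dimension. Our goal is to
find the exponent, for an arbitrary polynomial. We work in the setting of the
strong convergence theorems of \cite{HT, Ma, CM}, with spikes added.

\begin{notation} \label{not:model}
We write $\tr$ for the unnormalized trace of matrices of any size,
$\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $\smin$ for the least
singular value.

(1) $W_1, \ldots, W_k$ are independent random $N \times N$ matrices. Each
index $j$ is either {\em Gaussian}, when $W_j$ is Hermitian with density
proportional to $\exp(-N \tr W_j^2/2)$, or {\em unitary}, when $W_j$ is Haar
distributed on $U(N)$.

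(2) $A_N = A_N^{\circ} \oplus \Theta$ is a finite tuple of deterministic
$N \times N$ matrices. Here $\Theta$ is a fixed tuple of $m \times m$
matrices, the {\em spikes}, and $m = 0$ is allowed. We assume that
$A_N^{\circ}$ converges {\em strongly} to a tuple $a$ in a unital
$C^*$-algebra with a faithful tracial state $\tau$. That is, for every
$*$-polynomial $q$, the normalized trace and the norm of $q(A_N^{\circ})$
tend to $\tau(q(a))$ and $\|q(a)\|$.

(3) $P$ is a $d \times d$ matrix of $*$-polynomials in these letters, taken
modulo the relations which make each $W_j$ selfadjoint or unitary. We put
\[
P_N = P(W_1, \ldots, W_k, A_N), \qquad P_{\infty} = P(w_1, \ldots, w_k, a),
\]
where $w_j$ is standard semicircular or Haar unitary, and
$w_1, \ldots, w_k, \{a\}$ are free with respect to a faithful trace, still
denoted by $\tau$. On matrices over this algebra we use
$\Tr = \tr \otimes \tau$.

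(4) For events $\mathcal{E}_N(\delta)$ which increase with $\delta > 0$, the
notation $\bP(\mathcal{E}_N(\delta)) \asymp e^{-NI}$ means that
\[
\lim_{\delta \to 0} \liminf_{N \to \infty} \tfrac1N \log \bP(\mathcal{E}_N(\delta))
= \lim_{\delta \to 0} \limsup_{N \to \infty} \tfrac1N \log \bP(\mathcal{E}_N(\delta))
= -I .
\]
\end{notation}

\subsection{The largest eigenvalue.}

The large deviations of the largest eigenvalue were found for one Gaussian
matrix by Ben Arous, Dembo and Guionnet \cite{BDG}, and for its rank one
deformations by Ma\"{\i}da \cite{Mai}. The method of tilting by spherical
integrals \cite{GH} has since been applied to sums $A + UBU^*$ \cite{GM2}, to
deformed Wigner matrices \cite{McK}, to generalized sample covariance
matrices \cite{HM} and to linear pencils in Gaussian matrices \cite{GHR}. For
polynomials in Haar unitaries alone, Austin \cite{Au2} obtained a large
deviation principle for the norm, with a rate defined through an entropy of
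representations of the free group. We do not know of an earlier result which
covers general polynomials in Gaussian or deterministic matrices, or which
gives a finite-dimensional formula for a general polynomial.

\begin{theorem} \label{thm:top}
Suppose that $P$ is selfadjoint. Let $\lambda_N$ be the largest eigenvalue of
$P_N$, and let $I : \bR \to [0, \infty]$ be given by Equation \eqref{eq:I}
below.

(1) The function $I$ has compact sublevel sets. The eigenvalue $\lambda_N$
converges in probability to $\rho := \max \{ x : I(x) = 0 \}$, the function
$I$ is non-decreasing on $[\rho, \infty)$, and
\[
\bP( |\lambda_N - x| \leq \delta ) \asymp e^{-N I(x)}
\quad \mbox{for every } x \geq \rho .
\]

(2) If there are no spikes, then $\rho = \max \spec P_{\infty}$, and
$\lambda_N$ satisfies the full large deviation principle at speed $N$. The
good rate function is $I$ on $[\rho, \infty)$ and $+\infty$ on
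$(-\infty, \rho)$.
\end{theorem}

Applied to $P^*P$, part (2) gives the large deviation principle for the norm
of any polynomial.

\subsection{The rate function, and a generalization of Theorem \ref{thm:top}.}

The formula for $I$ uses a linearization in which every row involves only one
of the independent families.

\begin{definition} \label{def:split}
Let $z \in \bC$. A {\em splitting} of $z - P$ is an $n \times n$ matrix of
$*$-polynomials
\[
T = \begin{pmatrix} T_{11} & T_{12} \\ T_{21} & T_{22} \end{pmatrix},
\]
with $T_{11}$ of size $d \leq n$, which has the following two properties.

(i) $T_{22}$ is lower triangular, each of its diagonal entries is $1$ or a
unitary letter $W_j$, and $T_{11} - T_{12} T_{22}^{-1} T_{21} = z - P$.

(ii) The rows of $T$ are distributed into matrices $B_0, B_1, \ldots, B_k$,
possibly empty, where $B_0$ involves only deterministic letters and where
$B_j = b_j + c_j W_j$ with scalar matrices $b_j, c_j$, for $1 \leq j \leq k$.
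\end{definition}

A splitting can be read off from the monomials of $P$; see Lemma
\ref{lem:exist}.

\begin{notation} \label{not:F}
{\em (The function $F$.)} Fix a splitting, and let $G$ run in the cone
$\cP_n$ of positive semidefinite $n \times n$ matrices. Below, $S$ and
$\omega$ are scalar $n \times n$ matrices.

(1) For a Gaussian index $j$ we put
\[
H_j(G) = \log\det(1 + c_j G c_j^*) + \min_{S = S^*}
\bigl\{ \tfrac12 \tr S^2 + \| b_j G^{1/2} + c_j G^{1/2} S \|_2^2 \bigr\}.
\]

(2) For a unitary index $j$ we put
\begin{multline*}
H_j(G) = \tr( b_j G b_j^* + c_j G c_j^* ) \\
+ \min_{\|S\| < 1} \bigl\{ 2 \operatorname{Re}
\tr( c_j G^{1/2} S G^{1/2} b_j^* ) - \log\det(1 - SS^*) \bigr\}.
\end{multline*}

(3) Let $Y = B_0(a)^* B_0(a)$. Writing ``$>0$'' for ``positive and
invertible'', we put
\begin{align*}
\Lambda^{\circ}(G) &= \sup \bigl\{ \Tr\log(\omega + Y) - \tr(\omega G) :
\ \omega + Y > 0 \bigr\}, \\
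\Lambda(G) &= \inf \bigl\{ \Lambda^{\circ}(G - \eta\eta^*)
+ |B_0(\Theta)\eta|^2 : \ \eta\eta^* \leq G \bigr\}.
\end{align*}
Here $\eta \in \bC^n \otimes \bC^m$ is also viewed as an $n \times m$ matrix.
Thus $\Lambda = \Lambda^{\circ}$ when there are no spikes. If there are no
deterministic letters at all, then
$\Lambda(G) = \tr(YG) - \log\det G - n$.

(4) Finally, $F = \Lambda + H_1 + \cdots + H_k$, and
\begin{equation} \label{eq:I}
I(z) = \liminf_{\tr G \to \infty} F(G) \; - \; \inf_{G \in \cP_n} F(G),
\end{equation}
with the convention that $I(z) = 0$ when both terms are $-\infty$.
\end{notation}

Theorem \ref{thm:top} will be derived from the next result, in which $P$ need
not be selfadjoint.

\begin{theorem} \label{thm:local}
For every $P$, every $z \in \bC$ and every splitting of $z - P$, one has
\begin{equation} \label{eq:local}
\bP \bigl( \smin(z - P_N) \leq \delta \bigr) \asymp e^{-N I(z)}
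\end{equation}
and $\inf F = 2 \Tr\log|z - P_{\infty}|$. Moreover, $I(z) = 0$ if and only if
$\smin(z - P_N) \to 0$ in probability. This happens for all
$z \in \spec P_{\infty}$, and for no other $z$ when there are no spikes.
\end{theorem}

\begin{remark}
(1) In particular, $I(z)$ does not depend on the splitting.

(2) For selfadjoint $P$ and real $z$, the event in \eqref{eq:local} says that
$P_N$ has an eigenvalue within $\delta$ of $z$. So the theorem covers every
gap of the spectrum. The zeros of $I$ outside $\spec P_{\infty}$ are the
typical outliers, which were studied in \cite{Sh, BBC}.

(3) For one GUE matrix and $x \in \bR$ we may take $T = x - W_1$ and $n = 1$.
Then
\[
F(G) = \frac{x^2 G}{1 + 2G} + \log\Bigl(1 + \frac1G\Bigr) - 1 .
\]
This gives the familiar rate
$I(x) = x^2/2 - 1 - 2\int \log|x - t| \, d\mu(t)$, where $\mu$ is the
semicircle law.
\end{remark}

One consequence of the formula is that there are only finitely many phase
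transitions in the absence of deterministic matrices.

\begin{corollary} \label{cor:analytic}
Let $P$ be a selfadjoint matrix polynomial in GUE matrices and Haar
unitaries. There is a finite subset of $\bR$ such that, on each complementary
interval, $I$ is either real-analytic or identically $+\infty$.
\end{corollary}

\subsection{c-freeness in the presence of an atypical outlier.}

An {\em alternating word} is a tuple $(q_1, \ldots, q_l)$ of $*$-polynomials
together with indices $j_1 \neq j_2 \neq \cdots \neq j_l$ in
$\{0, \ldots, k\}$, where $q_i$ involves only $W_{j_i}$, or only the
deterministic letters if $j_i = 0$. Let $M_i$ be the $N \times N$ matrix
obtained by evaluating $q_i$ and subtracting its normalized trace.

\begin{definition}
Let $\cQ$ be a finite set of alternating words, and let $\gamma > 0$. A
subspace $E \subseteq \bC^N$ with orthogonal projection $\Pi$ is
{\em $(\cQ, \gamma)$-c-free} if for every word in $\cQ$ one has
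\begin{equation} \label{eq:cfree}
\bigl\| \Pi M_1 M_2 \cdots M_l \Pi
- (\Pi M_1 \Pi)(\Pi M_2 \Pi) \cdots (\Pi M_l \Pi) \bigr\| \leq \gamma .
\end{equation}
\end{definition}

When $\dim E = 1$, the vanishing of the left-hand side is the product rule
of \cite{BLS} for the trace and a vector state. In general it is the
matrix-valued form of that rule, due to Boca \cite{Bo}.

\begin{theorem} \label{thm:cfree}
Let $z \notin \spec P_{\infty}$ satisfy $I(z) < \infty$, and let $n$ be the
size of a splitting of $z - P$. For all $\cQ$ and $\gamma$ there are
$\delta_0, c > 0$ with the following property. Let $0 < \delta \leq \delta_0$,
let $N$ be large, and condition on $\smin(z - P_N) \leq \delta$. Then, outside
an event of conditional probability at most $e^{-cN}$, every unit vector $u$
with $|(z - P_N)u| \leq \delta$ lies within distance $\gamma$ of
$\bC^d \otimes E$, for some $(\cQ, \gamma)$-c-free subspace $E$ of dimension
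$n$.
\end{theorem}

The point is that $n$ does not depend on $\cQ$ or $\gamma$. All mixed moments
at an atypical eigenvector are governed by one c-free product of bounded rank.

\subsection{Organization of the paper and some related remarks.}

Section 2 collects background and constructs splittings. Section 3 computes
the expectation of the integral of $\exp(-N|T\psi|^2)$ over vectors $\psi$
with a prescribed Gram matrix. Theorem \ref{thm:local} is proved in Section 4,
Theorem \ref{thm:top} and Corollary \ref{cor:analytic} in Section 5, and
Theorem \ref{thm:cfree} in Section 6.

The idea of comparing an integral over vectors with its expectation comes
from \cite{GH}. Writing a probability as a determinant times an annealed
density is the pattern of Kac--Rice computations such as \cite{ABC}. Lemma
\ref{lem:det} is a relative of the spherical integral of \cite{GM1} and of the
volume formula of \cite{Au1}. For semicircular pencils, other variational
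formulas for $\Tr\log|\cdot|$ are given in \cite{MS, Ka}. What we add is the
use of a splitting, which makes $|T\psi|^2$ both non-negative and a sum of
independent terms. The integral over very long vectors then detects whether
$T$ is nearly singular, and this yields the upper and the lower bound
together, without any analysis of a tilted model.

Three things are not done here. We treat only complex matrices. In the
presence of spikes we do not determine the deviations of $\lambda_N$ below
$\rho$. For non-selfadjoint $P$, Theorem \ref{thm:local} concerns the
pseudospectrum, and gives only an upper bound for the probability of an actual
eigenvalue near $z$.

\section{Background on concentration and on splittings}

\subsection{Review of some standard facts.}

We equip the space of tuples $(W_1, \ldots, W_k)$ with the Hilbert--Schmidt
metric. The law of the tuple satisfies a logarithmic Sobolev inequality with
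constant $O(1/N)$; see \cite{AGZ}, and \cite{MM} for the unitary group.
Consequently, for $L$-Lipschitz $f$ and for bounded locally Lipschitz $g$,
\begin{equation} \label{eq:conc}
\bP(|f - \bE f| \geq t) \leq 2 e^{-cNt^2/L^2}, \qquad
\operatorname{Var} g \leq \frac{C}{N} \, \bE |\nabla g|^2 ,
\end{equation}
where $c, C > 0$ are absolute constants. Put $\kappa = 1 + \max_j \|W_j\|$.
This is a Lipschitz function with bounded mean. Hence for all $p, M \geq 0$
there is a $K$ such that
\begin{equation} \label{eq:tight}
\bE \bigl[ \kappa^p \, 1_{\kappa > K} \bigr] \leq e^{-MN}
\quad \mbox{for large } N.
\end{equation}

By Voiculescu's asymptotic freeness theorem \cite{AGZ},
$(W_1, \ldots, W_k, A_N)$ converges almost surely in $*$-distribution to
$(w_1, \ldots, w_k, a)$. If there are no spikes, then the convergence is
strong \cite{Ma, CM}. Strong convergence extends to matrix coefficients, and
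implies Hausdorff convergence of the spectra of selfadjoint polynomials
\cite{Ma}.

\subsection{Splittings.}

\begin{lemma} \label{lem:exist}
Every $z - P$ has a splitting, which can be chosen to depend affinely on $z$.
\end{lemma}

\begin{proof}
Write $P = \sum_q p_q \otimes q$ with $p_q \in M_d(\bC)$, where $q$ runs in a
finite set of monomials which contains $1$ and is closed under deletion of the
first letter. Order this set by length. Introduce an unknown $\psi_q$ with $d$
components for each $q$. The block row of $T$ indexed by $1$ is
$z\psi_1 - \sum_q p_q \psi_q$. The block row indexed by $q = \ell q'$, where
$\ell$ is a letter, is
\[
\begin{cases}
W_j \psi_q - \psi_{q'} & \mbox{if $\ell = W_j^*$ with $j$ unitary,} \\
\psi_q - \ell \, \psi_{q'} & \mbox{otherwise.}
\end{cases}
\]
Setting the rows with $q \neq 1$ equal to zero gives $\psi_q = q \psi_1$, and
then the first row becomes $(z - P)\psi_1$. This proves (i), and (ii) is clear.
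\end{proof}

\begin{notation} \label{not:T}
For a splitting $T$ of $z - P$, we denote by $T_N$ and $T_{\infty}$ its
evaluations. We put $\sigma_N = \smin(T_N)$ and, for $s > 0$,
\[
D_N(s) = \tfrac1N \log\det(s + T_N^* T_N), \qquad
D(s) = \Tr\log(s + T_{\infty}^* T_{\infty}).
\]
As $s \to 0$, the number $D(s)$ decreases to
$D := 2\Tr\log|T_{\infty}| \in [-\infty, \infty)$.
\end{notation}

\begin{lemma} \label{lem:compare}
(1) $T_{\infty}$ is invertible if and only if $z \notin \spec P_{\infty}$, and
$D = 2\Tr\log|z - P_{\infty}|$.

(2) For every unit vector $u$ there is a unit vector $v$ with
$|T_N v| \leq |(z - P_N)u|$, whose first $d$ components form the vector $u/r$
for some $r \geq 1$. In particular $\sigma_N \leq \smin(z - P_N)$.

(3) For every $K$ there is a $C_K$ such that, when $\kappa \leq K$, one has
$r \leq C_K$ in (2), and $\smin(z - P_N) \leq C_K \sigma_N$ whenever
$\sigma_N \leq 1/C_K$.
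\end{lemma}

\begin{proof}
The entries of $T_{22}^{-1}$ are $*$-polynomials, and
\[
T = \begin{pmatrix} 1 & T_{12}T_{22}^{-1} \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} z - P & 0 \\ 0 & T_{22} \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ T_{22}^{-1}T_{21} & 1 \end{pmatrix}.
\]
The Fuglede--Kadison determinant is multiplicative, and equals $1$ on
unitaries and on unipotent triangular matrices. This gives (1). For (2),
normalize the vector $(u, -T_{22}^{-1}T_{21}u)$, which $T_N$ maps to
$((z - P_N)u, 0)$. When $\kappa \leq K$, this vector has bounded length, and
the factorization gives $\|T_N^{-1}\| \leq C(1 + \|(z - P_N)^{-1}\|)$ with $C$
depending on $K$. This proves (3).
\end{proof}

\begin{lemma} \label{lem:bulk}
(1) For all $s, \eps > 0$ there is a $c > 0$ such that
$\bP(|D_N(s) - D(s)| > \eps) \leq e^{-cN^2}$ for large $N$.

(2) If $z \in \spec P_{\infty}$, then for every $\delta > 0$ there is a
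$c > 0$ such that $\bP(\sigma_N > \delta) \leq e^{-cN^2}$ for large $N$.

(3) $\sigma_N$ is a Lipschitz function of $(W_1, \ldots, W_k)$, with a
constant independent of $N$.
\end{lemma}

\begin{proof}
The matrix $T_N$ depends affinely on the $W_j$, through the fixed matrices
$c_j$. The list of singular values of a matrix is a $1$-Lipschitz function of
the matrix, for the Euclidean norms (Mirsky's inequality). This gives (3). It
also shows that $\frac1N \tr g(|T_N|)$ has Lipschitz constant $O(N^{-1/2})$,
for every Lipschitz function $g$. This quantity converges in probability to
$\Tr g(|T_{\infty}|)$. So by \eqref{eq:conc} it is within any given distance
of its limit, except with probability $e^{-cN^2}$.

For (1), take $g(t) = \log(s + t^2)$. For (2), take $g(t) = (\delta - t)_+$.
An element of a finite von Neumann algebra is invertible when its modulus is.
Hence $0 \in \spec |T_{\infty}|$, and $\Tr g(|T_{\infty}|) > 0$ because $\tau$
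is faithful.
\end{proof}

\section{Integrals over vectors with a prescribed Gram matrix}

\begin{notation}
{\em (Framework of the section.)} We fix a splitting of size $n$, and assume
that $N \geq 2n$. A vector $\psi \in \bC^n \otimes \bC^N$ is viewed as an
$n \times N$ matrix, so that $(b \otimes M)\psi = b \psi M^t$. Its {\em Gram
matrix} is $\psi\psi^* \in \cP_n$, and
$\langle (\omega \otimes 1)\psi, \psi \rangle = \tr(\omega\psi\psi^*)$. We
denote by $d\psi$ the Lebesgue measure multiplied by $(N/\pi)^{nN}$. Thus
\begin{equation} \label{eq:gauss}
\int e^{-N \langle M\psi, \psi \rangle} \, d\psi = \frac{1}{\det M}
\quad \mbox{for } M > 0 \mbox{ in } M_n(\bC) \otimes M_N(\bC).
\end{equation}
\end{notation}

\begin{defrem} \label{def:rate}
Let $\nu_N$ be measures on a locally compact metric space, and let $L$ be a
function on it with values in $(-\infty, \infty]$. We say that the $\nu_N$
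{\em have rate $L$} when the following holds at every point $x$.

(a) For each real $t < L(x)$, some neighbourhood $\cO$ of $x$ satisfies
$\limsup \frac1N \log \nu_N(\cO) \leq -t$.

(b) Every neighbourhood $\cO$ of $x$ satisfies
$\liminf \frac1N \log \nu_N(\cO) \geq -L(x)$.

By finite coverings, (a) gives
$\limsup \frac1N \log\nu_N(\mathcal{K}) \leq -\inf_{\mathcal{K}} L$ for compact
$\mathcal{K}$. The following three rules are immediate. Rates add under
products of measures. Under a proper continuous map, the rate is replaced by
its infimum over the fibres. Multiplication by $e^{-Nh_N}$, where $h_N$ tends
locally uniformly to a continuous function $h$, adds $h$ to the rate.
\end{defrem}

\begin{lemma} \label{lem:random}
Let $1 \leq j \leq k$. The expectation of $\exp(-N|B_j\psi|^2)$ depends only
on $G = \psi\psi^*$. If it is written as $\exp(-N H_{j,N}(G))$, then
$H_{j,N} \to H_j$ locally uniformly on $\cP_n$, and $H_j$ is continuous.
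\end{lemma}

\begin{proof}
Write $\psi = G^{1/2}V$, where $V$ has orthonormal rows. The law of $W_j$ is
invariant under transposition and under unitary conjugation, so we may take
$V = (1 \ \ 0)$. Let $(S \ \ S')$ be the first $n$ rows of $W_j^t$, with $S$
square. Then
\begin{equation} \label{eq:corner}
|B_j\psi|^2 = \| b_j G^{1/2} + c_j G^{1/2} S \|_2^2
+ \| c_j G^{1/2} S' \|_2^2 .
\end{equation}

Suppose that $j$ is Gaussian. Then $S$ and $S'$ are independent. The entries
of $S'$ are independent complex Gaussians of variance $1/N$, so the second
term of \eqref{eq:corner} contributes the factor
$\det(1 + c_j G c_j^*)^{-(N-n)}$. The matrix $S$ is Hermitian, with density
proportional to $\exp(-N\tr S^2/2)$. By completing the square, the first term
contributes $e^{-N h(G)}$, where $h(G)$ is the minimum in Notation
\ref{not:F}(1), times a positive continuous function of $G$ which does not
depend on $N$. The claim follows.

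Suppose that $j$ is unitary. Then $S'S'^* = 1 - SS^*$, and \eqref{eq:corner}
equals
\[
\tr(b_j G b_j^* + c_j G c_j^*)
+ 2\operatorname{Re}\tr(c_j G^{1/2} S G^{1/2} b_j^*).
\]
The corner $S$ has density proportional to $\det(1 - SS^*)^{N - 2n}$ on
$\{\|S\| < 1\}$; see \cite{Co2}. Laplace's method gives
$H_{j,N}(G) \to H_j(G)$. The displayed expression is continuous in $G$,
uniformly for $\|S\| \leq 1$. So the $H_{j,N}$ are equicontinuous, and the
convergence is locally uniform.
\end{proof}

\begin{lemma} \label{lem:det}
Let $\nu_N$ be the image of the measure $\exp(-N|B_0(A_N)\psi|^2) \, d\psi$
under $\psi \mapsto \psi\psi^*$. Then the $\nu_N$ have rate $\Lambda$.
\end{lemma}

\begin{proof}
In the first three steps we assume that there are no spikes. Put
$Y_N = B_0(A_N)^* B_0(A_N)$.

\vspace{4pt}
{\em Step 1: the upper bound.} Let $\omega + Y > 0$. By strong convergence,
the spectrum of $\omega + Y_N$ stays in a compact subset of $(0, \infty)$ for
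large $N$. Hence $\frac1N \log\det(\omega + Y_N) \to \Tr\log(\omega + Y)$. By
\eqref{eq:gauss},
\[
\nu_N(\cO) \leq \exp\Bigl( N \sup_{G' \in \cO} \tr(\omega G') \Bigr)
\det(\omega + Y_N)^{-1}.
\]
Choosing $\omega$ and then shrinking $\cO$ gives (a) of Definition
\ref{def:rate}.

If $G$ is singular, then taking $\omega > 0$ large on $\ker G$ shows that
$\Lambda^{\circ}(G) = \infty$. So it remains to prove (b) for $G > 0$.

\vspace{4pt}
{\em Step 2: a lower bound.} For $\Sigma > 0$ in $M_n(C^*(1,a))$ put
$e(\Sigma) = \Tr(Y\Sigma) - \Tr\log\Sigma - n$, and let
\[
L(G) = \inf \{ e(\Sigma) : (\mathrm{id} \otimes \tau)(\Sigma) = G \}.
\]
We claim that $\liminf \frac1N \log\nu_N(\cO) \geq -e(\Sigma)$ whenever $\cO$
is open and contains $(\mathrm{id} \otimes \tau)(\Sigma)$. By approximation in
norm, we may assume that $\Sigma = q(a)q(a)^* + \eps$, with $q$ a matrix
polynomial and $\eps > 0$. Let $\Sigma_N = q(A_N)q(A_N)^* + \eps$, and let
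$\psi$ be the Gaussian vector with law
\[
(\det\Sigma_N)^{-1} \exp(-N\langle \Sigma_N^{-1}\psi, \psi \rangle) \, d\psi .
\]
For $M$ of bounded norm, $\langle M\psi, \psi \rangle$ has mean
$\frac1N \tr(M\Sigma_N)$ and variance $O(1/N)$. Therefore, in probability,
\[
\psi\psi^* \to (\mathrm{id} \otimes \tau)(\Sigma), \qquad
\langle Y_N\psi, \psi \rangle \to \Tr(Y\Sigma), \qquad
\langle \Sigma_N^{-1}\psi, \psi \rangle \to n .
\]
The claim now follows from
\[
\nu_N(\cO) = \det\Sigma_N \cdot \bE \Bigl[ 1_{\psi\psi^* \in \cO} \,
\exp\bigl( N \langle (\Sigma_N^{-1} - Y_N)\psi, \psi \rangle \bigr) \Bigr].
\]
So (b) holds with $L$ in the place of $\Lambda^{\circ}$.

\vspace{4pt}
{\em Step 3: $L(G) \leq \Lambda^{\circ}(G)$ for $G > 0$.} The function $L$ is
convex, because $e$ is. It is finite on the open cone, since
$-\tr G \leq L(G) \leq e(G \otimes 1)$. It therefore has a subgradient
$-\omega = -\omega^*$ at $G$. This means that for every $\Sigma > 0$,
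\begin{equation} \label{eq:dual}
\Tr((\omega + Y)\Sigma) - \Tr\log\Sigma - n \geq L(G) + \tr(\omega G).
\end{equation}
Suppose that the negative part $(\omega + Y)_-$ were non-zero. Since $\tau$ is
faithful, the choice $\Sigma = 1 + t(\omega + Y)_-$ with $t \to \infty$ would
send the left-hand side to $-\infty$. Hence $\omega + Y \geq 0$. Now take
$\Sigma = (\omega + \eps + Y)^{-1}$ in \eqref{eq:dual}. As
$\Tr((\omega + Y)\Sigma) \leq n$, we get
\[
\Lambda^{\circ}(G) \geq \Tr\log(\omega + \eps + Y) - \tr((\omega + \eps)G)
\geq L(G) - \eps \tr G .
\]
Letting $\eps \to 0$ finishes the case without spikes.

\vspace{4pt}
{\em Step 4: spikes.} Write $\psi = (\psi^{\circ} \ \ \eta)$, with $\eta$ of
size $n \times m$. The measure in the statement is a product of measures in
$\psi^{\circ}$ and in $\eta$. The first three steps give the rate
$\Lambda^{\circ}$ for $G^{\circ} = \psi^{\circ}\psi^{\circ *}$; having $N - m$
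columns rather than $N$ changes none of the limits. The variable $\eta$ lives
in a fixed dimension, and has rate $|B_0(\Theta)\eta|^2$. The map
$(G^{\circ}, \eta) \mapsto G^{\circ} + \eta\eta^*$ is continuous and proper, so
the rules of Remark \ref{def:rate} apply.
\end{proof}

\begin{proposition} \label{prop:annealed}
The measures
\[
\cO \mapsto \bE \int_{\psi\psi^* \in \cO} e^{-N|T_N\psi|^2} \, d\psi
\]
on $\cP_n$ have rate $F$.
\end{proposition}

\begin{proof}
One has $|T_N\psi|^2 = \sum_{j=0}^k |B_j\psi|^2$, and for fixed $\psi$ the
summands are independent. So the measure in question is
$\exp(-N\sum_{j \geq 1} H_{j,N}) \, \nu_N$. Apply Lemmas \ref{lem:random} and
\ref{lem:det}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}

\begin{notation}
We keep Notation \ref{not:T}. For $R > 0$ we put
\[
Z_N(R) = \int_{R/2 \leq |\psi|^2 \leq 2R} e^{-N|T_N\psi|^2} \, d\psi,
\qquad F_R = \inf_{\tr G \geq R/2} F(G).
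\]
As $R \to \infty$, the number $F_R$ increases to
$F_{\infty} := \liminf_{\tr G \to \infty} F(G)$. Since
$|\psi|^2 = \tr\psi\psi^*$, Proposition \ref{prop:annealed} gives
\begin{equation} \label{eq:Zup}
\limsup_N \tfrac1N \log \bE Z_N(R) \leq -F_R
\end{equation}
and
\begin{equation} \label{eq:Zlow}
\liminf_N \tfrac1N \log \bE Z_N(R) \geq -F(G) \quad \mbox{when } \tr G = R.
\end{equation}
\end{notation}

The next lemma is deterministic. It says that for large $R$ the integral
$Z_N(R)$ is roughly $e^{-ND}$ when $T_N$ is nearly singular, and is negligible
otherwise.

\begin{lemma} \label{lem:quenched}
Let $s, R > 0$.

(1) $\displaystyle \int_{|\psi|^2 \leq 2R} e^{-N|T_N\psi|^2} d\psi
\leq \exp\bigl( N(2sR - D_N(s)) \bigr)$.

(2) The ball $|\psi|^2 \leq 2R$ has measure at most $(e^2R^n)^N$. Hence
$Z_N(R) \leq \exp\bigl( N(2 + n\log R - \sigma_N^2 R/2) \bigr)$.

(3) Let $v$ be a unit vector with $|T_N v| \leq \delta$, and put
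$\beta = 2\delta\sqrt{2nR} + \delta^2R$. Then
\[
\int_{|\psi - \sqrt{R}v|^2 \leq 2n/s} e^{-N|T_N\psi|^2} \, d\psi
\geq \tfrac12 \exp\bigl( -N(D_N(s) + \beta) \bigr).
\]
This also holds for $R = 0$. If $R \geq 32n/s$, then the domain of integration
is contained in that of $Z_N(R)$.
\end{lemma}

\begin{proof}
On the ball $|\psi|^2 \leq 2R$ one has $1 \leq e^{Ns(2R - |\psi|^2)}$. Together
with \eqref{eq:gauss}, this gives (1). The same inequality with $s = 1/R$
gives the bound on the measure of the ball, and (2) follows.

For (3), consider the probability measure
\[
e^{ND_N(s)} \exp\bigl( -N(|T_N\zeta|^2 + s|\zeta|^2) \bigr) \, d\zeta .
\]
Under it, $|T_N\zeta|^2 + s|\zeta|^2$ has mean $n$. So the set where this
quantity is at most $2n$ has probability at least $1/2$. On this set one has
$|\zeta|^2 \leq 2n/s$ and
\[
|T_N(\sqrt{R}v + \zeta)|^2 \leq \bigl( \delta\sqrt{R} + |T_N\zeta| \bigr)^2
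\leq \beta + |T_N\zeta|^2 + s|\zeta|^2 .
\]
Substituting $\psi = \sqrt{R}v + \zeta$ gives the inequality. If
$R \geq 32n/s$, then $|\zeta| \leq \sqrt{R}/4$, which gives the last assertion.
\end{proof}

In what follows we replace $D_N(s)$ by $D(s) \pm \eps$, by using Lemma
\ref{lem:bulk}(1). The exceptional event has probability at most $e^{-cN^2}$.
By Lemma \ref{lem:quenched}(2), its contribution to the expectation of an
integral over a fixed ball is at most $e^{-cN^2 + O(N)}$, which is negligible.

\begin{lemma} \label{lem:inf}
One has $\inf F = D$.
\end{lemma}

\begin{proof}
Take expectations in Lemma \ref{lem:quenched}(3) with $R = 0$, and use the
upper bound of Proposition \ref{prop:annealed}. This gives
$\inf F \leq D(s)$ for all $s > 0$. Conversely, let $G \in \cP_n$ and
$2R > \tr G$. Take expectations in Lemma \ref{lem:quenched}(1), and use the
lower bound of the same proposition. This gives $F(G) \geq D(s) - 2sR$. Now let
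$s \to 0$ in both inequalities.
\end{proof}

\begin{lemma} \label{lem:upper}
For every $s > 0$ one has
\[
\lim_{\delta \to 0} \limsup_N \tfrac1N \log \bP(\sigma_N \leq \delta)
\leq D(s) - F_{\infty}.
\]
\end{lemma}

\begin{proof}
Let $R \geq 32n/s$. When $\sigma_N \leq \delta$ and $D_N(s) \leq D(s) + \eps$,
Lemma \ref{lem:quenched}(3) gives
$Z_N(R) \geq \frac12 \exp(-N(D(s) + \eps + \beta))$. By Markov's inequality and
\eqref{eq:Zup},
\[
\limsup_N \tfrac1N \log \bP(\sigma_N \leq \delta)
\leq D(s) + \eps + \beta - F_R .
\]
Let $\eps \to 0$, then $\delta \to 0$, which makes $\beta \to 0$, and finally
$R \to \infty$.
\end{proof}

\begin{lemma} \label{lem:lower}
If $D > -\infty$, then for every $\delta > 0$ one has
\[
\liminf_N \tfrac1N \log \bP(\sigma_N \leq \delta) \geq D - F_{\infty}.
\]
\end{lemma}

\begin{proof}
We may assume that $F_{\infty} < \infty$. By Lemma \ref{lem:inf}, $F_{\infty}$
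is then finite. Fix $\eps > 0$. Choose $G$ with $F(G) \leq F_{\infty} + \eps$,
and with $R := \tr G$ so large that
\begin{equation} \label{eq:Rlarge}
2 + n\log R - \delta^2R/2 < -F_{\infty} - \eps .
\end{equation}
Use Lemma \ref{lem:quenched}(1) when $\sigma_N \leq \delta$, and Lemma
\ref{lem:quenched}(2) otherwise. For each $s > 0$ this gives
\begin{multline*}
\bE Z_N(R) \leq \bP(\sigma_N \leq \delta) \, e^{N(2sR - D(s) + \eps)} \\
+ e^{N(2 + n\log R - \delta^2R/2)} + e^{-cN^2 + O(N)} .
\end{multline*}
By \eqref{eq:Zlow} and \eqref{eq:Rlarge}, the last two terms are exponentially
smaller than the left-hand side. Hence
\[
\liminf_N \tfrac1N \log \bP(\sigma_N \leq \delta)
\geq D(s) - 2sR - F_{\infty} - 2\eps .
\]
Let $s \to 0$ with $R$ fixed, and then $\eps \to 0$.
\end{proof}

\begin{ad-hoc}
{\bf Conclusion of the proof of Theorem \ref{thm:local}.}
The formula for $\inf F$ follows from Lemmas \ref{lem:inf} and
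\ref{lem:compare}(1).

Suppose that $z \in \spec P_{\infty}$. Then $\bP(\sigma_N \leq \delta) \to 1$
for all $\delta > 0$, by Lemma \ref{lem:bulk}(2). Lemma \ref{lem:upper} gives
$F_{\infty} \leq D$, so $F_{\infty} = D$ and $I(z) = 0$. If
$z \notin \spec P_{\infty}$, then $D > -\infty$, and Lemmas \ref{lem:upper} and
\ref{lem:lower} apply. In both cases
\begin{equation} \label{eq:sigma}
\bP(\sigma_N \leq \delta) \asymp e^{-NI(z)} .
\end{equation}

By Lemma \ref{lem:compare}, for $\delta \leq 1/C_K$ one has
\[
\{ \smin(z - P_N) \leq \delta \} \subseteq \{ \sigma_N \leq \delta \}
\subseteq \{ \smin(z - P_N) \leq C_K\delta \} \cup \{ \kappa > K \}.
\]
In view of \eqref{eq:tight}, this turns \eqref{eq:sigma} into
\eqref{eq:local}. It also shows that $\smin(z - P_N)$ tends to $0$ in
probability exactly when $\sigma_N$ does.

If $\sigma_N \to 0$ in probability, then $I(z) = 0$ by \eqref{eq:sigma}.
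Otherwise there is a $\delta > 0$ such that $\bE\sigma_N \geq 2\delta$ along a
subsequence. By Lemma \ref{lem:bulk}(3) and \eqref{eq:conc},
$\bP(\sigma_N \leq \delta)$ is exponentially small along this subsequence, so
$I(z) > 0$. Finally, if there are no spikes and $z \notin \spec P_{\infty}$,
then strong convergence gives $\sigma_N \to \|T_{\infty}^{-1}\|^{-1} > 0$.
\hfill $\square$
\end{ad-hoc}

\section{Proofs of Theorem \ref{thm:top} and of Corollary \ref{cor:analytic}}

Throughout this section $P$ is selfadjoint, so that
$\smin(x - P_N) = \dist(x, \spec P_N)$ for real $x$. This distance is
$1$-Lipschitz in $x$, hence \eqref{eq:local} shows that $I$ is lower
semicontinuous. By \eqref{eq:tight}, the norm $\|P_N\|$ is exponentially tight,
so $I(x) \to \infty$ as $|x| \to \infty$. Thus $I$ has compact sublevel sets,
and $\rho$ is well defined.

\begin{lemma} \label{lem:lln}
One has $\lambda_N \to \rho$ in probability.
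\end{lemma}

\begin{proof}
Since $I(\rho) = 0$, Theorem \ref{thm:local} gives
$\dist(\rho, \spec P_N) \to 0$ in probability. On the other hand, every
$x > \rho$ has a neighbourhood which meets $\spec P_N$ with exponentially small
probability. Finitely many of these cover any interval $[\rho + \eps, M]$, and
$\|P_N\|$ is tight.
\end{proof}

An eigenvalue near $x$ need not be the largest one. The next lemma shows that
this makes no difference at the exponential scale.

\begin{lemma} \label{lem:strip}
If $\rho < t < t' < y$, then
\[
\liminf_N \tfrac1N \log \bP(t \leq \lambda_N \leq t') \geq -I(y).
\]
\end{lemma}

\begin{proof}
We may assume that $I(y) < \infty$. Let $\phi$ equal $0$ on $(-\infty, t]$,
equal $1$ on $[t', \infty)$, and be affine in between. The function
$\lambda_N$ of $(W_1, \ldots, W_k)$ is locally Lipschitz, with
$|\nabla\lambda_N| \leq C\kappa^p$ for some $C, p$ independent of $N$. Apply
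the Poincar\'e inequality \eqref{eq:conc} to $\phi(\lambda_N)$. For every $K$
we get
\begin{align*}
\bP(\lambda_N \leq t) \, \bP(\lambda_N \geq t')
&\leq \operatorname{Var} \phi(\lambda_N) \\
&\leq C' \Bigl( K^{2p} \, \bP(t \leq \lambda_N \leq t')
+ \bE[\kappa^{2p} 1_{\kappa > K}] \Bigr),
\end{align*}
with $C'$ independent of $N$ and $K$. The first factor on the left tends to
$1$, by Lemma \ref{lem:lln}. The second is at least
$\bP(\dist(y, \spec P_N) \leq y - t')$, which is at least
$e^{-N(I(y) + o(1))}$ by \eqref{eq:local}. For large $K$, the last term on the
right is negligible by \eqref{eq:tight}.
\end{proof}

\begin{ad-hoc}
{\bf Proof of Theorem \ref{thm:top}.}
(1) If $|\lambda_N - x| \leq \delta$, then $\dist(x, \spec P_N) \leq \delta$.
So the upper bound follows from \eqref{eq:local}. The lower bound at
$x = \rho$ is given by Lemma \ref{lem:lln}. At $x > \rho$ it is given by Lemma
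\ref{lem:strip}, with $y = x$, $t = x - \delta$ and $t' = x - \delta/2$. For
$\rho < x < y$, the same lemma with $[t, t'] = [x - \delta, x + \delta]$ shows
that $I(x) \leq I(y)$.

(2) By Theorem \ref{thm:local}, the zero set of $I$ is now
$\spec P_{\infty}$. Let $x < \rho$, and take a splitting of $\rho - P$. Given
$K$, choose $\delta \leq 1/C_K$ with $C_K\delta < \rho - x$. By Lemma
\ref{lem:compare}(3), the event $\lambda_N \leq x$ implies that
$\sigma_N > \delta$ or $\kappa > K$. Lemma \ref{lem:bulk}(2) and
\eqref{eq:tight} then give $\frac1N \log \bP(\lambda_N \leq x) \to -\infty$.

We thus have matching local bounds at every real point. Together with
exponential tightness, they give the full large deviation principle
\cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}.
\hfill $\square$
\end{ad-hoc}

\begin{ad-hoc}
{\bf Proof of Corollary \ref{cor:analytic}.}
Use the splitting of Lemma \ref{lem:exist}. As there are no deterministic
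letters, $F$ is built from semialgebraic functions of $(x, G, S)$ and
logarithms, by taking sums and minima. So it is definable in the real
exponential field, and by \eqref{eq:I} so is $I$. By \cite{DM}, a definable
subset of $\bR$ is a finite union of points and intervals, and a definable real
function of one variable is analytic outside a finite set.
\hfill $\square$
\end{ad-hoc}

\section{Proof of Theorem \ref{thm:cfree}}

We use the following consequence of the Weingarten calculus
\cite{Co1, CDG}. Take deterministic $N \times N$ matrices of norm at most $L$,
and conjugate each of them by one of several independent Haar unitaries. Then
the expected normalized trace of their product differs by $O(N^{-2})$ from the
value given by freeness. The constant depends only on $L$ and on the number of
factors. This estimate is what makes such matrices infinitesimally free. When
one of the factors has rank one, it yields c-freeness, as was observed in
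\cite{CDG, CG}. We need the following uniform version of that observation.

\begin{lemma} \label{lem:vortex}
Given $n, l, L$ and $\gamma > 0$, there are $c > 0$ and $N_0$ such that the
following holds for $N \geq N_0$. Let $E \subseteq \bC^N$ have dimension $n$.
Let $O_0, \ldots, O_k$ be independent Haar unitaries of $E^{\perp}$, extended
by the identity on $E$. Let $M_1, \ldots, M_l$ be deterministic matrices of
trace $0$ and norm at most $L$, and let $j_1 \neq j_2 \neq \cdots \neq j_l$.
Then the matrices $M_i' = O_{j_i} M_i O_{j_i}^*$ satisfy \eqref{eq:cfree}, except
with probability at most $e^{-cN}$. The same is true if $O_0$ is replaced by
$1$.
\end{lemma}

\begin{proof}
Insert $1 = \Pi + \Pi^{\perp}$ between consecutive factors of
$\Pi M_1' \cdots M_l' \Pi$. The term without $\Pi^{\perp}$ is the one subtracted
in \eqref{eq:cfree}. Every other term contains a factor
\[
\Pi M_g' \Pi^{\perp} M_{g+1}' \Pi^{\perp} \cdots \Pi^{\perp} M_h' \Pi,
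\qquad g < h .
\]
The $n^2$ entries of such a factor are Lipschitz functions of the $O_j$, with a
constant depending only on $l$ and $L$. By \eqref{eq:conc}, it suffices to show
that their expectations are $O(1/N)$.

Such an entry has the form
$\langle O_{j_g}^* \widetilde{M}_{g+1} \cdots \widetilde{M}_{h-1} O_{j_h} \xi,
\xi' \rangle$. Here $\xi, \xi' \in E^{\perp}$ are deterministic vectors of norm
at most $L$, and $\widetilde{M}_i$ is the compression of $M_i'$ to
$E^{\perp}$. If $j_g \neq j_h$, the expectation is $0$, as one sees by
multiplying $O_{j_h}$ by a phase on $E^{\perp}$.

Suppose that $j_g = j_h = j$, so that $h \geq g + 2$. The normalized trace of
$\widetilde{M}_i$ is $O(1/N)$, so we may centre these matrices at the cost of
an error $O(1/N)$. The entry is the unnormalized trace of
\[
(O_j \xi \xi'^* O_j^*) \, \widetilde{M}_{g+1} \cdots \widetilde{M}_{h-1}.
\]
The indices in this product alternate, and all factors after the first are
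centred. So freeness assigns to it the value $0$. Its expected unnormalized
trace is therefore $N \cdot O(N^{-2})$.

For the last assertion, conjugate all the $M_i'$ by $O_0^*$. This does not
affect \eqref{eq:cfree}, and the $O_0^*O_j$ with $j \geq 1$ are again
independent Haar unitaries of $E^{\perp}$.
\end{proof}

\begin{ad-hoc}
{\bf Conclusion of the proof of Theorem \ref{thm:cfree}.}
Write $I = I(z) = F_{\infty} - D$, where both terms are finite. Choose $K$ such
that $\bP(\kappa > K) \leq e^{-N(I + 1)}$ for large $N$. For almost every
$\psi \in \bC^n \otimes \bC^N$, the $n$ components of $\psi$ span an
$n$-dimensional subspace $E_{\psi}$. Call $\psi$ {\em bad} when $E_{\psi}$ is
not $(\cQ, \gamma)$-c-free. Let $Z_N'(R)$ be the part of the integral $Z_N(R)$
which comes from bad vectors, multiplied by $1_{\kappa \leq K}$.

Fix $\psi$, and conjugate each $W_j$ by an independent Haar unitary $O_j$ of
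$E_{\psi}^{\perp}$. This preserves the law of $(W_1, \ldots, W_k)$ and the
value of $\kappa$. It also preserves $|T_N\psi|^2$: since
$(1 \otimes O_j)\psi = \psi$, the vector $B_j\psi$ is merely multiplied by
$1 \otimes O_j$. Apply Lemma \ref{lem:vortex} to each word of $\cQ$,
conditionally on the $W_j$, and then integrate over $\psi$. We obtain an
$\alpha \in (0,1)$, depending on $K$, $\cQ$ and $\gamma$ but not on $R$, such
that for large $N$
\begin{equation} \label{eq:bad}
\bE Z_N'(R) \leq e^{-\alpha N} \, \bE Z_N(R).
\end{equation}

Now choose $s > 0$ with $D(s) \leq D + \alpha/8$. Next, choose
$R \geq 32n/s$ such that
\[
F_R \geq F_{\infty} - \alpha/4, \qquad C_K \sqrt{2n/(sR)} \leq \gamma .
\]
Finally, choose $\delta_0$ such that $\beta \leq \alpha/4$ in Lemma
\ref{lem:quenched}(3), for all $\delta \leq \delta_0$.

Suppose that $\kappa \leq K$, that $D_N(s) \leq D + \alpha/4$, and that the
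conclusion of the theorem fails for some unit vector $u$ with
$|(z - P_N)u| \leq \delta$. Let $v$ and $r \leq C_K$ be given by Lemma
\ref{lem:compare}. If $|\psi - \sqrt{R}v|^2 \leq 2n/s$, then the first $d$
components of $r\psi/\sqrt{R}$ form a vector of $\bC^d \otimes E_{\psi}$ which
lies within distance $\gamma$ of $u$. So almost every such $\psi$ is bad, and
Lemma \ref{lem:quenched}(3) gives
\[
Z_N'(R) \geq \tfrac12 \, e^{-N(D + \alpha/2)} .
\]
By Markov's inequality, \eqref{eq:bad} and \eqref{eq:Zup}, the probability of
this last event is at most
\[
\exp\bigl( N(D + \alpha/2 - \alpha - F_R + o(1)) \bigr)
\leq \exp\bigl( -N(I + \alpha/4 - o(1)) \bigr).
\]
The events $\kappa > K$ and $D_N(s) > D + \alpha/4$ have smaller probability
than this bound. On the other hand, \eqref{eq:local} shows that the event on
which we condition has probability at least $e^{-N(I + o(1))}$. The theorem
follows, with $c = \alpha/5$.
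\hfill $\square$
\end{ad-hoc}

\end{document}
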